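\documentclass[preprint]{elsarticle}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newproof{pf}{Proof}
\newproof{potA}{Proof of Theorem~\ref{thm:main}}
\newproof{potB}{Proof of Theorem~\ref{thm:mono}}
\newproof{potC}{Proof of Theorem~\ref{thm:comb}}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\S{\mathbf{S}}
\def\cO{\mathcal{O}}
\def\conv{\operatorname{conv}}
\def\supp{\operatorname{supp}}
\def\one{\mathbf{1}}

\begin{document}
\begin{frontmatter}
\title{Extremal configurations for the colourful selection theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\S_1,\ldots,\S_{d+1}$ be sets of $n$ points in general position in $\R^d$. By theorems of Gromov and Karasev, some point lies in a positive fraction of the colourful simplices. We determine what happens when this fraction is as small as it can be. If no point lies in more than a fraction $(d+1)!/(d+1)^{d+1}+o(1)$ of them, then each colour splits into $d+1$ equal parts so that, up to $o(n^{d+1})$ exceptions, the oriented simplices containing a certain point are the terms of a determinant. In particular, this fraction is the optimal one. We deduce that a point set which is nearly extremal for B\'ar\'any's first selection lemma is nearly extremal for the centrepoint theorem. The proof combines the Kawamata--Viehweg vanishing theorem with a rigidity theorem for signed octahedral systems.
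\end{abstract}
\end{frontmatter}

\section{Introduction}

Consider $d+1$ finite sets $\S_1,\ldots,\S_{d+1}$ in $\R^d$, called {\em colours}. A {\em colourful simplex} is an element of $\S_1\times\cdots\times\S_{d+1}$. The {\em colourful simplicial depth} of a point $x$ is the number of colourful simplices whose convex hull contains $x$. When each colour has $d+1$ points and contains $x$ in its convex hull, this depth is at least $d^2+1$, as conjectured by Deza, Huang, Stephen, and Terlaky~\cite{DHST} and proved by Sarrabezolles~\cite{Sar}. The question came from B\'ar\'any's first selection lemma~\cite{Bar}, which says that some point lies in a positive fraction of the simplices spanned by a finite set. Behind it lie two larger questions: how deep a point can always be found, and what do the worst configurations look like?

Put
$$c_d=\frac{(d+1)!}{(d+1)^{d+1}}.$$
Bukh, Matou\v sek, and Nivasch~\cite{BMN} constructed sets with no point in more than a fraction $c_d+o(1)$ of the simplices. The matching lower bound is due to Boros and F\"uredi~\cite{BF} in the plane, and was recently obtained in every dimension by Norin (see~\cite[Section~7]{Tv}). For $d+1$ different colours, Gromov~\cite{Gro} and Karasev~\cite{Kar} proved the lower bound $1/(d+1)!$, which Jiang~\cite{Jia} raised to $2d/((d+1)(d+1)!)$. We know of no description of the extremal configurations in general dimension, with or without colours. The purpose of this paper is to give one.

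A configuration is in {\em general position} if no $d+1$ of its points lie on a hyperplane. For a colourful simplex $\sigma$, let $\chi_x(\sigma)\in\{-1,1\}$ be the orientation of $\sigma$ if $x\in\conv\sigma$, and let $\chi_x(\sigma)=0$ otherwise. A partition is {\em balanced} if the sizes of its parts differ by at most one.

\begin{theorem}\label{thm:main}
For every $d\geq1$ and $\varepsilon>0$ there are $\delta>0$ and $n_0$ with the following property. Let $\S_1,\ldots,\S_{d+1}$ be a configuration in general position in $\R^d$ with $|\S_i|=n\geq n_0$, in which every point of $\R^d$ has colourful simplicial depth at most $(c_d+\delta)n^{d+1}$. Then there are a point $x$ and balanced partitions $\S_i=A_{i,1}\cup\cdots\cup A_{i,d+1}$ such that
$$\chi_x(v_1,\ldots,v_{d+1})=\det\big(\one_{A_{i,j}}(v_i)\big)_{i,j=1}^{d+1}$$
for all but at most $\varepsilon n^{d+1}$ colourful simplices.
\end{theorem}

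The determinant is nonzero on $(c_d+o(1))n^{d+1}$ simplices. It follows that {\em every} configuration has a point of colourful simplicial depth at least $c_d\prod_i|\S_i|$: replace each point by many nearby copies, so that the colours have the same large size, and apply the theorem. Taking all colours equal to the set of~\cite{BMN} shows that $c_d$ cannot be improved, and a perturbation of this example satisfies the hypothesis of the theorem.

Without colours, the conclusion has a geometric form. Recall that the {\em halfspace depth} of $z$ in a set $P$ is the least number of points of $P$ in a closed halfspace containing $z$. The centrepoint theorem provides a point of halfspace depth at least $|P|/(d+1)$.

\begin{theorem}\label{thm:mono}
For every $d\geq1$ and $\varepsilon>0$ there are $\delta>0$ and $n_0$ with the following property. Let $P$ be a set of $n\geq n_0$ points in general position in $\R^d$, and suppose that no point lies in more than $(1+\delta)(n/(d+1))^{d+1}$ of the $d$-simplices spanned by $P$.
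\begin{enumerate}
\item[\textup{(i)}] There are a point $x$ and a balanced partition of $P$ into $d+1$ parts such that the family of simplices containing $x$ and the family of transversals of the partition differ in at most $\varepsilon n^{d+1}$ members.
\item[\textup{(ii)}] The space $\R^d$ is covered by $d+1$ closed halfspaces, each containing at most $(\frac1{d+1}+\varepsilon)n$ points of $P$. In particular, no point has larger halfspace depth than this.
\end{enumerate}
\end{theorem}

Thus a set which beats the centrepoint theorem by a constant factor also beats the first selection lemma by a constant factor. In the plane, the link between these two depths goes back to~\cite{BF}. We do not obtain an explicit value of $\delta$, and we do not claim a converse to either theorem. We know Norin's theorem only through the account in~\cite{Tv}; it is not used below.

Section~\ref{sec:prelim} introduces signed octahedral systems and proves that the simplices containing a suitable point satisfy an algebraic condition. Section~\ref{sec:proof} shows that, in a nearly extremal configuration, this condition forces the determinant.

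\section{Preliminaries}\label{sec:prelim}

Throughout the paper, $q=d+1\geq2$ is fixed and $u=n/q$, so that $c_dn^q=q!\,u^q$.

\subsection{Signed octahedral systems}\label{subsec:oct}

Let $V_1,\ldots,V_q$ be finite sets and $V=V_1\times\cdots\times V_q$. A {\em $j$-flat} of $V$ is obtained by fixing $q-j$ coordinates; the other $j$ are its {\em directions}. {\em Lines} and {\em planes} are the $1$-flats and the $2$-flats. A {\em box} is a product $A_1\times\cdots\times A_q$, and $A_i$ is its {\em $i$-side}.

A {\em signed octahedral system} is a function $\chi:V\to\{-1,0,1\}$ such that
\begin{equation}\label{eq:oct}
\sum_{e\in\{0,1\}^q}(-1)^{e_1+\cdots+e_q}\chi(v_1^{e_1},\ldots,v_q^{e_q})=0
\qquad\text{whenever }v_i^0,v_i^1\in V_i\text{ for all }i.
\end{equation}
Its support is an octahedral system in the sense of~\cite{Sar}. If $y$ is not in the convex hull of $d$ or fewer points of a configuration, then $\chi_y$ is a signed octahedral system. This is the oriented form of the Octahedron Lemma~\cite{BM,DHST}. Indeed, the sum in~\eqref{eq:oct} vanishes trivially if $v_i^0=v_i^1$ for some $i$. Otherwise it is, up to sign, the degree at $y$ of a map from the boundary of the cross-polytope, a $d$-sphere, to $\R^d$, and this degree is zero.

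We shall perturb configurations. By compactness, if the perturbation is small enough, any family of simplices with a common point afterwards already had a common point before. Orientations of nondegenerate simplices are preserved. We call a configuration {\em generic} if it is in general position and no $d+1$ disjoint subsets with at most $d$ points each have a common point in their convex hulls. Almost every perturbation is generic.

\subsection{Polynomials vanishing on simplices}

Assign distinct complex numbers $\xi_v$ to the points $v$ of a configuration with $|\S_i|=n$. A colourful simplex $(v_1,\ldots,v_q)$ is then identified with the point $(\xi_{v_1},\ldots,\xi_{v_q})$ of $\C^q$. The aim of this subsection is the following statement.

\begin{proposition}\label{prop:deep}
Consider a generic configuration, and suppose that $u'=u-d^2-1$ is positive. There is a point $x\in\R^d$ such that, for every integer $K\geq1$, no nonzero polynomial of degree at most $Ku'$ in each variable vanishes to order at least $K$ at all the colourful simplices containing $x$.
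\end{proposition}

We use three published results on complex projective varieties. The {\em dual complex} of a simple normal crossing (snc) divisor has a vertex for each component of the divisor, and a $k$-simplex for each connected component of an intersection of $k+1$ of them.
\begin{enumerate}
\item[(A)] Given finitely many divisors and nonzero ideal sheaves on a smooth projective variety $Y$, there is a birational morphism $\pi:X\to Y$, with $X$ smooth and projective, such that the ideals become locally principal and the pull-backs of the divisors are supported on one snc divisor (Hironaka; see~\cite[Section~9.1]{Laz}).
\item[(B)] If $L$ is a nef and big $\Q$-divisor with snc support on a smooth projective variety $X$, then $H^i(X,\cO_X(-\lceil L\rceil))=0$ for $i<\dim X$ (Kawamata--Viehweg vanishing and Serre duality; see~\cite[Section~9.1]{Laz}).
\item[(C)] If $A$ is a reduced snc divisor on such a variety, with dual complex $\Gamma$, then $H^i(\Gamma,\C)$ embeds in $H^i(A,\cO_A)$ for every $i$ (see~\cite[Lemma~3.63]{Kol}).
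\end{enumerate}
Combining (B) and (C) to control a dual complex is a familiar device in birational geometry; compare~\cite{KX}.

\begin{lemma}\label{lem:acyclic}
Let $X$ be a smooth projective rational variety of dimension $q$, and let $L=\sum_Ea_EE$ be a nef and big $\Q$-divisor with snc support. The dual complex of $A=\sum_{a_E>0}E$ is nonempty, and its reduced rational homology vanishes in degrees at most $q-2$.
\end{lemma}
\begin{pf}
For a small rational $s>0$ we have $\lceil sL\rceil=A$. By (B), $H^i(X,\cO_X(-A))=0$ for $i<q$. The case $i=0$ shows that $A\neq0$. The sequence $0\to\cO_X(-A)\to\cO_X\to\cO_A\to0$ gives $H^i(A,\cO_A)=H^i(X,\cO_X)$ for $i\leq q-2$. As $X$ is rational, this group is $\C$ for $i=0$ and vanishes for $i>0$. Now apply (C).
\end{pf}

A {\em face} is a nonempty set of points with at most one point of each colour. The faces form a simplicial complex $\Delta$. For $v\in\S_i$ put $\ell_v=t_i-\xi_v\in\C[t_1,\ldots,t_q]$, and for a face $\rho$ let $I_\rho$ be the ideal generated by the $\ell_v$ with $v\in\rho$. A {\em certificate} for a point $x\in\R^d$ consists of an integer $K\geq1$ and a nonzero polynomial $F$, of degree less than $Kn$ in each variable, such that
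$$F\in I_\rho^{\,qK}\qquad\text{for every face $\rho$ with }x\in\conv\rho.$$

\begin{lemma}\label{lem:cover}
Some point of $\R^d$ has no certificate.
\end{lemma}
\begin{pf}
Suppose that every point has one. We construct a chain map contradicting the Hopf trace formula.

Let $C$ be a cube containing the configuration. A certificate for $x$ is a certificate for all points near $x$. We can therefore triangulate $C$ so that each vertex $p$ has a certificate $(K_p,F_p)$ valid on its closed star.

Let $Y=(\mathbb P^1)^q$, let $H_v$ be the closure of $\{\ell_v=0\}$ in $Y$, and let $D=\sum_vH_v$. Let $Z_p$ be $1/K_p$ times the closure of the divisor of zeros of $F_p$. The $\Q$-divisor $D-Z_p$ has positive degree in each factor, so it is ample. By (A), choose $\pi:X\to Y$ so that the ideal $\cO(-H_v)+\cO(-H_w)$ becomes locally principal for all $v,w$, and so that $\pi^*D$ and all the $\pi^*Z_p$ are supported on one snc divisor. Let $\Gamma$ be its dual complex.

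For $y\in C$ with barycentric coordinates $\lambda_p(y)$, put $Z_y=\sum_p\lambda_p(y)Z_p$ and write
$$\pi^*(D-Z_y)=\sum_Ea_E(y)E.$$
Let $\Gamma_y$ be the subcomplex of $\Gamma$ induced by the $E$ with $a_E(y)>0$. The $a_E$ are rational linear forms in the $\lambda_p$, so their signs at $y$ are also attained by a rational convex combination of the divisors $\pi^*(D-Z_p)$. Such a combination is nef and big. By Lemma~\ref{lem:acyclic}, $\Gamma_y$ is nonempty and rationally acyclic in degrees at most $d-1$.

Consider a vertex $E$ of $\Gamma_y$. Let $h_v(E)$ be the coefficient of $E$ in $\pi^*H_v$, let $h=\max_vh_v(E)$, and let $\rho(E)$ be the set of points $v$ attaining this maximum. Since $Z_y$ is effective, $h>0$. The divisors $H_v$ of one colour are pairwise disjoint. Hence $\rho(E)$ is a face, and the coefficient of $E$ in $\pi^*D$ is at most $qh$. If $y\in\conv\rho(E)$, then $F_p\in I_{\rho(E)}^{\,qK_p}$ whenever $\lambda_p(y)>0$. The coefficient of $E$ in $\pi^*Z_y$ is then at least $qh$, contrary to $a_E(y)>0$. Thus
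\begin{equation}\label{eq:miss}
y\notin\conv\rho(E)\qquad\text{for every vertex $E$ of }\Gamma_y.
\end{equation}

Suppose that two such components $E,E'$ meet. At a common point, local equations of $\pi^*H_v$ and $\pi^*H_w$ generate a principal ideal of the local ring, so one divides the other. Consequently $h_v-h_w$ cannot be positive on $E$ and negative on $E'$. It follows that one of $\rho(E),\rho(E')$ contains the other. Choose a point $\theta(E)\in\rho(E)$ for each $E$. This defines a simplicial map $\theta:\bigcup_y\Gamma_y\to\Delta$, since the image of a simplex is contained in the largest of the sets $\rho(E)$ attached to its vertices. By~\eqref{eq:miss}, $\theta$ sends each simplex of $\Gamma_y$ to a face whose convex hull misses $y$.

Refine the triangulation of $C$ to a triangulation $T$ in which every $\conv\rho$ is a subcomplex and every $a_E$ has constant sign on each open simplex. For $\tau\in T$, put $\Gamma_\tau=\Gamma_y$, where $y$ is the barycentre of $\tau$. By continuity of the $a_E$, we have $\Gamma_{\tau'}\subseteq\Gamma_\tau$ whenever $\tau'\subseteq\tau$. Since $\dim T=d$, induction on dimension gives an augmentation-preserving chain map $\alpha$, with rational coefficients, such that $\alpha(\tau)$ is supported on $\Gamma_\tau$. In the same way there is an augmentation-preserving chain map $\beta$ from $\Delta$ to $T$ such that $\beta(\rho)$ is supported on $\conv\rho$.

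The support of $\beta\theta\alpha(\tau)$ misses the barycentre of $\tau$. Hence $\beta\theta\alpha$ has trace zero in every dimension. But $C$ is contractible and $\beta\theta\alpha$ preserves the augmentation, so the alternating sum of these traces is $1$.
\end{pf}

\begin{pf}[Proof of Proposition~\ref{prop:deep}]
Let $x$ have no certificate. Among the sets of at most $d$ points whose convex hull contains $x$, take a maximal pairwise disjoint family, and let $W$ be its union. Then $W$ meets all these sets, and $|W|\leq d^2$ by genericity. If $G$ were a polynomial as in the statement, then
$$F=\Big(G\prod_{v\in W}\ell_v^K\Big)^q$$
would have degree at most $qK(u'+d^2)<Kn$ in each variable. It would be a certificate for $x$: the factor $G^q$ takes care of the faces with $q$ points, and the other factor takes care of the smaller faces.
\end{pf}

\section{Proof of the main results}\label{sec:proof}

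We work with sequences of systems in which $|V_1|=\cdots=|V_q|=n\to\infty$, and all $o(\cdot)$ terms refer to such a sequence. The main theorems follow from a rigidity statement.

\begin{theorem}\label{thm:comb}
Let $\chi$ be a signed octahedral system, and let $g$ be obtained from it by changing $o(n^q)$ values to zero. Suppose that $|\supp g|=(1+o(1))q!\,u^q$ and that, uniformly, every $j$-flat with $1\leq j\leq\min(3,q)$ contains at most $(1+o(1))j!\,u^j$ elements of $\supp g$. Then, along a subsequence, there are balanced partitions $V_i=A_{i,1}\cup\cdots\cup A_{i,q}$ such that $\chi(v_1,\ldots,v_q)=\det(\one_{A_{i,j}}(v_i))$ with $o(n^q)$ exceptions.
\end{theorem}

We first derive Theorems~\ref{thm:main} and~\ref{thm:mono}. The point is that vanishing conditions imposed on a crowded flat are linearly dependent, so Proposition~\ref{prop:deep} leaves little room for such flats.

\begin{potA}
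Suppose that the theorem fails for some $\varepsilon$, and take a sequence of counterexamples with $n\to\infty$ and $\delta\to0$. It suffices to obtain the conclusion, with $o(n^q)$ exceptions, for small generic perturbations of a subsequence. Indeed, the conclusion provides $(c_d-o(1))n^q$ simplices with a common point in the perturbed configuration. They have a common point, and the same orientations, in the original one, and this point lies in only $o(n^q)$ further simplices.

So assume that the configurations are generic. Take $x$ as in Proposition~\ref{prop:deep}, and let $\Omega=\supp\chi_x$. Let $0<\eta\leq1$ and $\gamma=\eta/(4q)$. As long as some $j$-flat with $1\leq j<q$ contains at least $(1+\eta)j!\,u^j$ of the remaining elements of $\Omega$, remove these elements and call them a {\em group}. Let $R$ be the union of the groups. We claim that
\begin{equation}\label{eq:count}
q!\,(u')^q\leq|\Omega|-\gamma^q|R|.
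\end{equation}

Keep $n$ fixed and let $K\to\infty$ through multiples of $q$. The polynomials $G$ of degree at most $Ku'$ in each variable form a space of dimension at least $(Ku')^q$. Vanishing to order $K$ at one point is expressed by $\binom{K+q-1}{q}=K^q/q!+O(K^{q-1})$ linear equations.

Consider a group of $m$ points in a $j$-flat. Let $w$ denote the $j$ free variables and $z$ the other variables, translated so that the flat lies in $\{z=0\}$. Write $G=\sum_az^aG_a(w)$. The equations of the group say that, for $|a|<K$, the polynomial $G_a$ vanishes to order $K-|a|$ at $m$ points. When $|a|\leq\gamma K$, these are at least $m(1-\gamma)^jK^j/j!$ equations on at most $(Ku)^j$ coefficients. The number of redundant ones is therefore at least
$$\frac{K^j}{j!}\Big(m(1-\gamma)^j-j!\,u^j\Big)
\geq\frac{mK^j}{j!}\Big(1-\frac\eta4-\frac1{1+\eta}\Big)
\geq\frac{m\gamma K^j}{j!}.$$
There are at least $(\gamma K)^{q-j}/(q-j)!$ such exponents $a$. Hence we may discard at least $m\gamma^qK^q/q!$ equations of the group without changing the set of solutions. The groups are disjoint, so the whole system has rank at most $(|\Omega|-\gamma^q|R|)K^q/q!+O(K^{q-1})$. By Proposition~\ref{prop:deep} it has no nonzero solution, which proves~\eqref{eq:count}.

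By hypothesis $|\Omega|\leq(1+o(1))q!\,u^q$. If $\eta$ tends to zero slowly enough, \eqref{eq:count} gives $|\Omega|=(1+o(1))q!\,u^q$ and $|R|=o(n^q)$.

Choose $y$ very close to $x$ and outside the convex hulls of all sets of at most $d$ points. Then $\chi_y$ is a signed octahedral system with support contained in $\Omega$. It agrees with $\chi_x$ except on simplices having $x$ on their boundary. These meet the set $W$ from the proof of Proposition~\ref{prop:deep}, so there are $O(n^{q-1})$ of them. Theorem~\ref{thm:comb} now applies with $\chi=\chi_y$ and $g=\chi_y\one_{\Omega\setminus R}$, and gives the required contradiction.
\end{potA}

\begin{potB}
We prove (i). Take $q$ copies of $P$ as colours and perturb them slightly. Only $O(n^{q-1})$ colourful simplices use two copies of one point, so the colourful simplicial depth is everywhere at most $(1+\delta)q!\,u^q+O(n^{q-1})$. Apply Theorem~\ref{thm:main} with a small $\varepsilon'$, and regard $A_i=A_{i,i}$ as a subset of $P$. All but $O(\varepsilon')n^q$ tuples of $A_1\times\cdots\times A_q$ consist of distinct points, are positively oriented, and contain a common point $x$.

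On the tuples with $v_i,v_j\in A_i\cap A_j$, exchanging $v_i$ and $v_j$ reverses the orientation. At least half of these tuples are thus exceptional, and $|A_i\cap A_j|=O(\sqrt{\varepsilon'})n$. Changing $O(\sqrt{\varepsilon'})n$ points makes $A_1,\ldots,A_q$ a balanced partition of $P$, and then $u^q-O(\sqrt{\varepsilon'})n^q$ of its transversals contain $x$. As $x$ lies in at most $(1+\delta)u^q$ simplices, (i) follows.

We prove (ii). Draw a sample $R_i$ of $k\geq q$ independent uniform points from each $A_i$. By the $\varepsilon$-net theorem~\cite{HW}, we can choose $k$, depending only on $d$ and $\varepsilon$, so that the following holds with probability more than $1/2$: for every $j$, each closed halfspace missing $R_j$ contains at most $\varepsilon|A_j|$ points of $A_j$. Use (i) with an error that is small in terms of $k$. Then, with probability more than $1/2$, the sampled points are distinct, and a simplex spanned by them contains $x$ exactly when it is a transversal. Fix a sample with both properties, and take $x$ as the origin.

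By Carath\'eodory's theorem, the origin is not in the convex hull of $\bigcup_{j\neq i}R_j$. Some linear form $f_i$ is therefore negative on this set, and the halfspace $\{f_i\geq0\}$ contains at most $|A_i|+\varepsilon(n-|A_i|)\leq u+\varepsilon n$ points of $P$.

It remains to show that these halfspaces cover $\R^d$. A transversal of the sample has the origin in its interior. Positive multiples $e_1,\ldots,e_q$ of its vertices therefore span $\R^d$ and sum to zero. Given $z=\sum_jb_je_j$, choose $i$ with $b_i$ maximal. Then $f_i(z)=\sum_{j\neq i}(b_j-b_i)f_i(e_j)\geq0$.
\end{potB}

We turn to Theorem~\ref{thm:comb}. Proposition~\ref{prop:boxes} shows that the system is essentially a union of $q!$ boxes, and Proposition~\ref{prop:det} determines how the boxes fit together. We give $V$ the uniform probability measure and write $E_i$ for the operator averaging over the $i$th coordinate.

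\begin{proposition}\label{prop:boxes}
Under the hypotheses of Theorem~\ref{thm:comb}, we have $\|E_iE_jg\|_2=o(1)$ for $i\neq j$. Moreover, there are $q!$ boxes $B$, with sides of size $u+o(n)$ and pairwise intersections of size $o(n^q)$, and signs $s(B)$, such that $g=\sum_Bs(B)\one_B$ with $o(n^q)$ exceptions.
\end{proposition}
\begin{pf}
The $E_i$ are commuting orthogonal projections, as in the Hoeffding decomposition. The operator $M=\sum_iE_i$ has its eigenvalues in $\{0,\ldots,q\}$, and the projection onto its kernel is $\prod_i(1-E_i)$. Averaging~\eqref{eq:oct} over $v_1^1,\ldots,v_q^1$ shows that this projection annihilates $\chi$. Hence
\begin{equation}\label{eq:spec}
0\leq\sum_{i\neq j}\|E_iE_j\chi\|_2^2=\langle\chi,M(M-1)\chi\rangle\leq q\,\langle\chi,(M-1)\chi\rangle.
\end{equation}
On the other hand, the bound on lines gives $|E_ig|\leq1/q+o(1)$ everywhere. Since $g^2=|g|$, we get $\langle g,(M-1)g\rangle\leq o(1)$. As $\|g-\chi\|_2=o(1)$, all terms of~\eqref{eq:spec} are $o(1)$. This proves the first assertion. It also shows that $\langle g,Mg\rangle=\|g\|_2^2+o(1)$, so that
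\begin{equation}\label{eq:lines}
g(\sigma)\,E_ig(\sigma)=1/q+o(1)\qquad\text{for all $i$ and all but $o(n^q)$ elements }\sigma\in\supp g.
\end{equation}

Let $\sigma$ be uniformly distributed on $\supp g$. We say {\em almost always} for ``with probability tending to $1$''. Let $N_i(\sigma)\subseteq V_i$ be the set of elements that can replace the $i$th coordinate of $\sigma$ without changing the value of $g$. By~\eqref{eq:lines} and the bound on lines, almost always $|N_i(\sigma)|=u+o(n)$. Let $\sigma^i$ be obtained by replacing the $i$th coordinate with a uniform element of $N_i(\sigma)$. Then $\sigma^i$ is again uniform on $\supp g$, and $N_i(\sigma^i)=N_i(\sigma)$. We claim that, almost always,
\begin{equation}\label{eq:stable}
|N_j(\sigma^i)\,\triangle\,N_j(\sigma)|=o(n)\qquad\text{for }j\neq i.
\end{equation}

Consider the plane through $\sigma$ with directions $i,j$, and let $U$ be the set of its elements at which $g$ equals $g(\sigma)$. The plane contains at most $(2+o(1))u^2$ elements of $\supp g$. The sum of $g$ over it is almost always $o(n^2)$, because $\|E_iE_jg\|_2=o(1)$ and $\supp g$ has positive density. So almost always $|U|\leq u^2+o(n^2)$.

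Now $|N_j(\sigma^i)|=u+o(n)$ almost always. Hence, almost always, at least $u^2-o(n^2)$ elements of $U$ have their $i$th coordinate in $N_i(\sigma)$. The same holds with $i$ and $j$ exchanged. Thus $U$ differs from $N_i(\sigma)\times N_j(\sigma)$ in $o(n^2)$ elements, which gives~\eqref{eq:stable}.

Put $\sigma_0=\sigma$ and $\sigma_k=(\sigma_{k-1})^k$ for $k=1,\ldots,q$, and let $B(\sigma)=\prod_iN_i(\sigma)$. Each $\sigma_k$ is uniform on $\supp g$. By~\eqref{eq:stable}, the set $N_k(\sigma_{k-1})$ from which the $k$th coordinate is drawn almost always differs from $N_k(\sigma)$ in $o(n)$ elements. So almost always the conditional law of $\sigma_q$ given $\sigma$ is within $o(1)$, in total variation, of the uniform law on $B(\sigma)$. Since $g(\sigma_q)=g(\sigma)$, there is a positive sequence $\zeta\to0$ for which $B(\sigma)$ is almost always {\em good}, in the following sense: its sides have size within $\zeta n$ of $u$, and $g$ equals a nonzero constant on all but $\zeta n^q$ of its elements.

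Suppose that two good boxes share more than $\sqrt\zeta\,n^q$ elements. In each direction, more than $\sqrt\zeta\,n^{q-1}$ lines meet both. On one of these lines, $g$ has at most $2\sqrt\zeta\,n$ zeros in the union of the boxes. By the bound on lines, the union of the two corresponding sides has size at most $u+o(n)$. So the two boxes differ in $o(n^q)$ elements.

Take a maximal family of good boxes with pairwise intersections of size at most $\sqrt\zeta\,n^q$. Each has density $q^{-q}+o(1)$, so the family has bounded size. Every good box differs from one of its members in $o(n^q)$ elements. Hence $\sigma_q$ almost always lies in the union of the family. As $\sigma_q$ is uniform, this union contains all but $o(n^q)$ elements of $\supp g$. Comparing sizes, the family has exactly $q!$ members for large $n$.
\end{pf}

\begin{proposition}\label{prop:det}
Let $X_1,\ldots,X_q$ be finite probability spaces in which every point has positive measure. Consider $q!$ boxes $B$ in their product, with all sides of measure $1/q$, and with signs $s(B)$. Suppose that
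\begin{enumerate}
\item[\textup{(a)}] every $j$-flat with $1\leq j\leq\min(3,q)$ meets at most $j!$ of the boxes;
\item[\textup{(b)}] the signs of the boxes meeting any plane sum to zero.
\end{enumerate}
Then there are partitions $X_i=A_{i,1}\cup\cdots\cup A_{i,q}$ into sets of measure $1/q$ such that $\sum_Bs(B)\one_B(v_1,\ldots,v_q)=\det(\one_{A_{i,j}}(v_i))$.
\end{proposition}
\begin{pf}
Say that two boxes {\em overlap in direction $i$} if their $i$-sides meet. By (a) for lines, two distinct boxes overlap in at most $q-2$ directions. By (a) and (b), a plane meets either no box, or exactly two boxes, of opposite signs.

We first describe the boxes meeting a $3$-flat, when $q\geq3$ and there is such a box. Two of them overlap in the $q-3$ fixed directions, hence in at most one direction of the flat. In each of its three directions, the statement about planes shows that every one of these boxes overlaps one of the opposite sign, and none of the same sign. So there are at least three boxes of each sign, and by (a) exactly three. In each direction, a box therefore overlaps exactly one other, and the two sides are equal, since each is covered by the other. In summary:
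\begin{enumerate}
\item[$(*)$] The flat meets three positive and three negative boxes. Two of the same sign have disjoint sides in the three directions. Two of opposite signs have equal sides in one direction and disjoint sides in the other two, and each box shares one side with each box of the opposite sign.
\end{enumerate}

Let $B$ be a box and $a\neq b$. Take a plane with directions $a,b$ meeting $B$, and let $B^{ab}=B^{ba}$ be the other box meeting it. By $(*)$, it has the same $i$-side as $B$ for every $i\notin\{a,b\}$. So $B^{ab}$ does not depend on the plane. It has sign $-s(B)$, and $(B^{ab})^{ab}=B$.

Let $i,a,b$ be distinct, and apply $(*)$ to a flat with these directions meeting $B$. The three boxes of sign $-s(B)$ are $B^{ab}$, $B^{ib}$, and $B^{ia}$. The box $B'=(B^{ab})^{ia}$ has sign $s(B)$ and shares its $b$-side with $B^{ab}$, so $B'\neq B$. It cannot share its $a$-side with $B^{ib}$, because $B$ does. Hence it shares its $i$-side with $B^{ib}$ and its $a$-side with $B^{ia}$. That is,
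\begin{equation}\label{eq:braid}
(B^{ab})^{ia}=(B^{ib})^{ab}=(B^{ia})^{ib}.
\end{equation}

Let $A_{i,i}(B)$ be the $i$-side of $B$, and for $j\neq i$ let $A_{i,j}(B)$ be the $i$-side of $B^{ij}$. The sets $A_{i,i}(B)$ and $A_{i,j}(B)$ are disjoint, as $B$ and $B^{ij}$ already overlap in $q-2$ other directions. For distinct $j,l\neq i$, the sets $A_{i,j}(B)$ and $A_{i,l}(B)$ are disjoint by $(*)$. So $A_{i,1}(B),\ldots,A_{i,q}(B)$ partition $X_i$.

We claim that passing from $B$ to $B^{ab}$ exchanges two columns of this array: if $\tau$ is the transposition of $a$ and $b$, then
\begin{equation}\label{eq:swap}
A_{i,j}(B^{ab})=A_{i,\tau(j)}(B)\qquad\text{for all }i,j.
\end{equation}
This holds by definition if $i,j\in\{a,b\}$, and we have seen it for $i=j\notin\{a,b\}$. Taking $i$-sides and $a$-sides in~\eqref{eq:braid} gives, for distinct $i,a,b$,
$$A_{i,a}(B^{ab})=A_{i,b}(B)\qquad\text{and}\qquad A_{a,i}(B^{ab})=A_{a,i}(B).$$
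These identities settle the cases in which exactly one of the two indices is in $\{a,b\}$. Finally, let $i,j,a,b$ be distinct. By~\eqref{eq:braid}, $B^{ab}=((B^{jb})^{ab})^{ja}$. Three applications of the first identity give
$$A_{i,j}(B^{ab})=A_{i,a}\big((B^{jb})^{ab}\big)=A_{i,b}(B^{jb})=A_{i,j}(B),$$
and~\eqref{eq:swap} is proved.

Fix a positive box $B$ and put $A_{i,j}=A_{i,j}(B)$. Write a permutation $\omega$ as a product of transpositions and apply~\eqref{eq:swap} repeatedly. We find that $\prod_iA_{i,\omega(i)}$ is one of the boxes and has the sign of $\omega$. This accounts for all $q!$ boxes.
\end{pf}

\begin{potC}
Take the boxes of Proposition~\ref{prop:boxes} and number them. Their $i$-sides cut $V_i$ into at most $2^{q!}$ atoms. Pass to a subsequence along which the signs are constant and the relative size of each atom converges. Let $X_i$ be the set of atoms with positive limit, weighted by these limits. We obtain $q!$ signed boxes in $X_1\times\cdots\times X_q$ with sides of measure $1/q$.

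A $j$-flat $\Phi$ of this product corresponds to a positive proportion of the $j$-flats of $V$, namely those whose fixed coordinates lie in the prescribed atoms. If $\Phi$ meets $k$ boxes, then these flats contain on average $(k+o(1))u^j$ elements of $\supp g$. This gives condition (a) of Proposition~\ref{prop:det}. If $\Phi$ is a plane with directions $a,b$, then the average of $E_aE_bg$ over the corresponding planes tends to $q^{-2}$ times the sum of the signs of the boxes meeting $\Phi$. Since $\|E_aE_bg\|_2=o(1)$, condition (b) holds too.

Proposition~\ref{prop:det} provides partitions of the $X_i$. Their parts correspond to disjoint subsets of $V_i$ of size $u+o(n)$, and changing $o(n)$ elements turns these into balanced partitions. The resulting determinant agrees with $g$, and hence with $\chi$, with $o(n^q)$ exceptions.
\end{potC}

\begin{thebibliography}{00}
\bibitem{Bar} I. B\'ar\'any, A generalization of Carath\'eodory's theorem, Discrete Math. 40 (1982) 141--152.

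\bibitem{BM} I. B\'ar\'any, J. Matou\v sek, Quadratically many colorful simplices, SIAM J. Discrete Math. 21 (2007) 191--198.

\bibitem{BF} E. Boros, Z. F\"uredi, The number of triangles covering the center of an $n$-set, Geom. Dedicata 17 (1984) 69--77.

\bibitem{BMN} B. Bukh, J. Matou\v sek, G. Nivasch, Stabbing simplices by points and flats, Discrete Comput. Geom. 43 (2010) 321--338.

\bibitem{DHST} A. Deza, S. Huang, T. Stephen, T. Terlaky, Colourful simplicial depth, Discrete Comput. Geom. 35 (2006) 597--604.

\bibitem{Gro} M. Gromov, Singularities, expanders and topology of maps. Part 2: From combinatorics to topology via algebraic isoperimetry, Geom. Funct. Anal. 20 (2010) 416--526.

\bibitem{HW} D. Haussler, E. Welzl, $\varepsilon$-nets and simplex range queries, Discrete Comput. Geom. 2 (1987) 127--151.

\bibitem{Jia} Z. Jiang, A slight improvement to the colored B\'ar\'any's theorem, Electron. J. Combin. 21 (2014), Paper 4.39.

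\bibitem{Kar} R. Karasev, A simpler proof of the Boros--F\"uredi--B\'ar\'any--Pach--Gromov theorem, Discrete Comput. Geom. 47 (2012) 492--495.

\bibitem{Kol} J. Koll\'ar, Singularities of the Minimal Model Program, Cambridge University Press, 2013.

\bibitem{KX} J. Koll\'ar, C. Xu, The dual complex of Calabi--Yau pairs, Invent. Math. 205 (2016) 527--557.

\bibitem{Laz} R. Lazarsfeld, Positivity in Algebraic Geometry II, Springer, 2004.

\bibitem{Sar} P. Sarrabezolles, The colourful simplicial depth conjecture, J. Combin. Theory Ser. A 130 (2015) 119--128.

\bibitem{Tv} Asymptotically sharp bounds for the number of Tverberg partitions, preprint, arXiv:2612.22686 (2026).
\end{thebibliography}
\end{document}
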